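\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\FJ}{\mathfrak C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Linf}{L^{\langle-\infty\rangle}}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\DeclareMathOperator{\Stab}{Stab}

\title{The Farrell-Jones conjecture is invariant under Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
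Let $\bar G$ be a sufficiently deep Dehn filling of a group $G$ along hyperbolically embedded subgroups $P_i$, with kernels $N_i$. We prove that $G$ and the groups $P_i/N_i$ satisfy the Full Farrell-Jones conjecture if and only if $\bar G$ and the groups $P_i$ do. One direction rests on a free product decomposition of the pre-image of every infinite cyclic subgroup of $\bar G$. The other rests on a covering theorem for acylindrical actions. That theorem also gives the conjecture for groups acting acylindrically on hyperbolic CAT(0) complexes, provided the vertex stabilizers satisfy it.
\end{abstract}

\section{Introduction}

The \emph{Farrell-Jones conjecture} predicts that the algebraic $K$- and $L$-theory of a group ring can be assembled from the virtually cyclic subgroups \cite{FJ}. It implies the Novikov conjecture and, in dimension at least five, the Borel conjecture \cite{Luck}. It holds for hyperbolic groups, CAT(0) groups and mapping class groups \cite{BLR,BL,Weg,BB}, and it passes to subgroups, products and directed colimits. Quotients are another matter: free groups satisfy the conjecture, so stability under all quotients is the conjecture itself. This article shows that it passes, in both directions, through the quotients called Dehn fillings.

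\medskip
We work with the following version. Let $E$ be the classifying space of $G$ for its virtually cyclic subgroups. An additive $G$-category $\mathcal A$, with an involution in the case of $L$-theory, gives assembly maps
\[
H^G_j(E;\mathbf K_{\mathcal A})\to H^G_j(\mathrm{pt};\mathbf K_{\mathcal A}),\qquad
H^G_j(E;\mathbf L^{\langle-\infty\rangle}_{\mathcal A})\to H^G_j(\mathrm{pt};\mathbf L^{\langle-\infty\rangle}_{\mathcal A}).
\]
A group $G$ satisfies the \emph{Full Farrell-Jones conjecture} if these maps are bijective in all degrees and with all coefficients, for $G\wr F$ and every finite group $F$. We write $\FJ$ for the class of such groups.

\medskip
Group theoretical Dehn fillings were introduced for relatively hyperbolic groups by Osin \cite{Osi07} and by Groves and Manning \cite{GM}. Dahmani, Guirardel and Osin extended them to hyperbolically embedded subgroups and proved that the kernel is a free product \cite{DGO}; see also \cite{Sun}. Antol\'in, Coulon and Gandini \cite{ACG} showed that, for finite index fillings of a relatively hyperbolic group, the pre-images of infinite cyclic subgroups are free products too. They deduced that a group hyperbolic relative to residually finite groups in $\FJ$ belongs to $\FJ$. Bartels proved this without residual finiteness \cite{Bar}. Further results in this line concern acylindrical actions on trees \cite{Kno}, suspensions of relatively hyperbolic groups \cite{AGH}, and many hierarchically hyperbolic groups, including some quotients of mapping class groups \cite{DMS}. Nishikawa and Petrosyan \cite{NP} proved excision under Dehn filling for the source of assembly maps.

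Our main result assumes neither relative hyperbolicity nor finite index.

\begin{theo}\label{main}
Let $\{P_1,\dots,P_m\}$ be a hyperbolically embedded family of subgroups of a group $G$. There is a finite set $\Phi\subset G\setminus\{1\}$ with the following property. Let $N_i\trianglelefteq P_i$ be normal subgroups disjoint from $\Phi$. Let $K$ be their normal closure in $G$, and put $\bar G=G/K$ and $\bar P_i=P_i/N_i$.
\begin{enumerate}
\item Each $\bar P_i$ embeds in $\bar G$, and $K$ is a free product of conjugates of the $N_i$.
\item Every $\bar g\in\bar G$ of infinite order has a pre-image $g$ such that $\langle g,K\rangle$ is the free product of a group $Q$ and of conjugates of the $N_i$. Here either $Q=\langle g\rangle$, or $g$ lies in a conjugate $P_i^t$ and $Q=\langle g\rangle N_i^t$.
\item The groups $G,\bar P_1,\dots,\bar P_m$ all belong to $\FJ$ if and only if $\bar G,P_1,\dots,P_m$ all belong to $\FJ$.
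\end{enumerate}
\end{theo}

Item (i) is due to \cite{DGO}. Item (ii) extends the main theorem of \cite{ACG} and is proved with its tools. The main point is (iii), and above all the passage from $G$ to $\bar G$. For relatively hyperbolic groups, (iii) follows from \cite{Bar}, which reduces everything to the peripheral subgroups. No such reduction is available for hyperbolically embedded subgroups, and to our knowledge both implications are new.

There is little room to weaken the hypotheses. The $P_i$ and $\bar P_i$ are subgroups of $G$ and $\bar G$, so the conditions on them are necessary. Moreover, every finitely presented group is a filling of a free group along an almost malnormal family of cyclic subgroups. Removing $\Phi$ from (iii) would therefore prove the conjecture for all groups.

\begin{coro}\label{powers}
Let $g\in G$ be an element of infinite order in a virtually cyclic hyperbolically embedded subgroup. There is $k\geq1$ such that, for every $j\geq1$, the group $G$ belongs to $\FJ$ if and only if $G/\langle\!\langle g^{jk}\rangle\!\rangle$ does.
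\end{coro}

This applies to every loxodromic WPD element \cite[Theorem 6.8]{DGO}. For instance, the conjecture for $\mathrm{Out}(F_n)$, $n\geq3$, is equivalent to the conjecture for its quotient by a suitable power of a fully irreducible element. Our method also extends Knopf's inheritance theorem \cite{Kno} from trees to complexes of any dimension.

\begin{theo}\label{cat}
Let $X$ be a piecewise Euclidean or piecewise hyperbolic simplicial complex with finitely many isometry types of simplices. Assume that $X$ is CAT(0) and Gromov hyperbolic. If $G$ acts acylindrically on $X$ by simplicial isometries, with vertex stabilizers in $\FJ$, then $G$ belongs to $\FJ$.
\end{theo}

\begin{coro}\label{artin}
Every two-dimensional Artin group of hyperbolic type belongs to $\FJ$.
\end{coro}

The conjecture was known for those that are also of large type \cite{DMS}. We do not settle whether an arbitrary acylindrical action on a hyperbolic space reduces the conjecture to the elliptic subgroups.

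\medskip
The strategy for passing from $G$ to $\bar G$ is as follows. The group $\bar G$ acts on a hyperbolic space which, away from some cone points, looks locally like a space with a $G$-action. We show that, apart from a periodic case, one can select a point on each ray of such a space so that the selection barely depends on the origin of the ray. Only five cases need to be distinguished (Theorem~\ref{markers}). The selected point plays the role of the large angles and long thin covers of \cite{Bar}. It lets us cut a compact $\bar G$-space into boundedly many pieces, over each of which the action lifts to a group in $\FJ$. That group may be $G$, which is not a subgroup of $\bar G$. We therefore extend the criteria of Bartels, L\"uck and Reich \cite{BLR,BL} to such lifts (Theorem~\ref{criterion}).

Section~\ref{hyp} fixes notation for hyperbolic spaces, and Section~\ref{secmarkers} proves Theorem~\ref{markers}. Section~\ref{rot} treats the geometry of fillings and proves (i) and (ii). Section~\ref{seclift} contains the criterion, and Section~\ref{secFJ} the applications.

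\section{Hyperbolic geometry}\label{hyp}

\paragraph{Notation and vocabulary.}
Let $X$ be a geodesic space and $\gro xyt=\frac12(d(x,t)+d(y,t)-d(x,y))$. We assume that $X$ is \emph{$\delta$-hyperbolic} for some $\delta>0$, meaning that $\gro xzt\geq\min\{\gro xyt,\gro yzt\}-\delta$ for all $x,y,z,t$. It follows that
\begin{equation}\label{ultra}
\tau\leq\gro yzt\quad\Longrightarrow\quad\bigl|\min\{\gro xyt,\tau\}-\min\{\gro xzt,\tau\}\bigr|\leq\delta .
\end{equation}
The symbol $O(\delta)$ stands for a quantity bounded by a universal multiple of $\delta$. The \emph{projection} of $x$ on a geodesic $[p,z]$ is its point at distance $\gro pxz$ from $z$. We use the stability of quasi-geodesics and the following standard facts; see \cite{BH,Cou}.
\begin{itemize}
\item[(H1)] If the projections of $x$ and $x'$ on $[p,z]$ are further apart than a universal multiple of $\delta$, then $[x,x']$ passes within $O(\delta)$ of every point between them.
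\item[(H2)] Points of $[p,z]$ and $[p',z]$ at the same distance $\tau\leq\gro p{p'}z$ from $z$ are $O(\delta)$ apart.
\item[(H3)] An isometry moving $x$ and $x'$ by at most $e$ moves each point of $[x,x']$ by at most $e+O(\delta)$.
\item[(H4)] An isometry $g$ that is not loxodromic moves some point by $O(\delta)$, and $d(x,g^jx)=o(j)$.
\end{itemize}

\begin{lemm}\label{max}
Let $h(x)=\max_k(d(x,z_k)+c_k)$, for finitely many $z_k\in X$ and $c_k\in\R$. There are $z\in X$ and $c\in\R$ such that $|h(x)-d(x,z)-c|\leq2\delta$ for all $x\in X$.
\end{lemm}

\begin{proof}
Choose $i,j$, possibly equal, that maximize $d(z_i,z_j)+c_i+c_j$, and call the maximum $2c$. Then $c\geq c_i,c_j$, so some $z\in[z_i,z_j]$ is at distance $c-c_i$ from $z_i$ and $c-c_j$ from $z_j$. Hyperbolicity gives
\[
d(x,z)+c-2\delta\leq\max\{d(x,z_i)+c_i,\ d(x,z_j)+c_j\}\leq h(x).
\]
For $x=z_k$ the middle term is at most $2c-c_k$. Hence $d(z_k,z)+c_k\leq c+2\delta$, and the upper bound on $h$ follows from the triangle inequality.
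\end{proof}

\paragraph{Acylindricity.}
An isometric action is \emph{acylindrical} if for every $e$ there are $R_0$ and $N$ such that any two points at distance at least $R_0$ are both moved by at most $e$ by at most $N$ elements. We need less.

\begin{defi}
The action is \emph{$e$-rigid} if there is $R_0$ such that, for any two points at distance at least $R_0$, only finitely many elements move both by at most $e$.
\end{defi}

\section{Markers}\label{secmarkers}

In this section $G$ is generated by a finite symmetric set $S$. We write $|g|$ for the word length and $B_k$ for the ball of radius $k$ about $1$.

\begin{defi}
A compact metric space $Z$ is \emph{good} if it is contractible and has a basis of open sets whose non-empty finite intersections are contractible. If $G$ acts on $Z$, an \emph{$(n,\eta)$-arrow} from $z$ to $z'$ is a triple $(z',s,z)$ with $s\in B_n$ and $d(sz,z')\leq\eta$. It \emph{lies in} $A\subset Z$ if $z,z'\in A$.
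\end{defi}

Arrows compose by the rule $(z'',s',z')(z',s,z)=(z'',s's,z)$. A product of $k$ arrows of type $(n,\eta)$, or of their inverses, is a $(kn,\eta')$-arrow, where $\eta'\to0$ as $\eta\to0$.

\begin{theo}\label{markers}
There is a universal constant $\Delta$ with the following property. Suppose that $G$ has a $\Delta\delta$-rigid action on a geodesic $\delta$-hyperbolic space $X$. Then $G$ acts on a good space $Z$ such that, for every $n\geq1$, there are a number $\eta>0$, a partition $Z=A_0\sqcup\dots\sqcup A_4$, a $G$-set $\mathcal L$ with virtually cyclic stabilizers, and maps $\mu\colon A_0\to\mathcal L$ and $\mu\colon Z\setminus A_0\to X$ satisfying the following.
\begin{enumerate}
\item If an $(n,\eta)$-arrow $(z',s,z)$ lies in $A_0$, then $s\mu(z)=\mu(z')$.
\item If it lies in $A_i$ for some $i\geq1$, then $d(s\mu(z),\mu(z'))\leq\Delta\delta$.
\end{enumerate}
\end{theo}

The proof occupies the rest of the section. Think of a point of $Z$ as a ray in $X$. If word balls advance slowly along the ray, the \emph{marker} $\mu$ is the average position of their front. If they advance quickly, rigidity and a symbolic argument single out a sparse set of positions on the ray, unless the ray follows an axis.

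We rescale so that $\delta=1$. We fix $o\in X$ and identify $a\in G$ with $ao$ when computing distances. Let $\lambda\geq1$ be an integer with $d(1,s)\leq\lambda$ for all $s\in S$.

\paragraph{The space $Z$.}
We use a convex variant of the horofunction compactification, which for non-proper hyperbolic spaces is studied in \cite{MT}. Restrict the functions of Lemma~\ref{max} to the orbit of $o$, and let $\tilde Z\subset\R^G$ be their closure under pointwise convergence. This set is stable under $G$, under adding constants and under taking maxima. Its elements are $1$-Lipschitz for $d$. Hence $Z=\tilde Z/\R$, which we identify with $\{h\in\tilde Z: h(1)=0\}$, is compact and metrizable.

The subsets of $Z$ defined by finitely many inequalities $h(a)-h(b)<c$ form a basis stable under finite intersections. Such a set contracts to any of its points $h_0$ through $h\mapsto\max\{h+\log(1-u),h_0+\log u\}$, for $u\in[0,1]$. So $Z$ is good.

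By Lemma~\ref{max}, on any finite set a function $h\in\tilde Z$ equals $d(\cdot,z)+c+O(1)$ for some $z\in X$ and $c\in\R$. We say that $(z,c)$ \emph{represents} $h$ on that set.

\paragraph{Heights.}
The group $G\times\R$ acts freely on $Y=G\times\tilde Z$, where $G$ acts diagonally and $\R$ adds constants. All choices depending on a point of $Y$ are made equivariantly. For $y=(g,h)$ and $a\in G$, put
\[
H_y(a)=\tfrac12\bigl(h(g)+h(a)-d(g,a)\bigr),\qquad\theta_k(y)=\min_{a\in gB_k}H_y(a).
\]
The \emph{height} $H_y$ is $1$-Lipschitz for $d$ and at most $h(g)$. Also $\theta_k-\lambda\leq\theta_{k+1}\leq\theta_k$. If $(z,c)$ represents $h$ on $\{g,a\}$, then
\begin{equation}\label{height}
H_y(a)=c+\gro gaz+O(1)=h(g)-\gro azg+O(1).
\end{equation}
So the height records the projection of $a$ on $[g,z]$. To \emph{truncate} a number to an interval is to replace it by the nearest point of that interval.

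\begin{lemm}\label{compare}
There is a universal integer $C\geq1$ with the following property. Let $y=(g,h)$, $y'=(g',h')$ and $k\leq l$. Assume that $g'\in gB_k$ and that $|h-h'|\leq1$ on $gB_l$.
\begin{enumerate}
\item For $j\leq l$ we have $\theta_{j+k}(y')\leq\theta_j(y)+C$.
\item For every $a\in G$, the truncations of $H_y(a)$ and $H_{y'}(a)$ to $[\theta_l(y),\theta_k(y)]$ differ by at most $C$. If $a\in gB_l$, it is enough to truncate from above.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{height} and hyperbolicity, $\theta_j(y)$ is, up to $O(1)$, the minimum of $\frac12(h(b)+h(b')-d(b,b'))$ over $b,b'\in gB_j$. Since $gB_j\subset g'B_{j+k}$, this gives (i).

For (ii), let $(z,c)$ and $(z',c')$ represent $h$ and $h'$ on $gB_l\cup\{a\}$. Let $w\in gB_l$ realize $\theta_l(y)$, and put $\tau=h(g)-\theta_l(y)$. Both $\gro wzg$ and $\gro w{z'}g$ equal $\tau+O(1)$, so $\gro z{z'}g\geq\tau-O(1)$. By \eqref{ultra}, $H_{(g,h)}(a)$ and $H_{(g,h')}(a)$ agree up to $O(1)$ after truncation from below at $\theta_l(y)$. If $a\in gB_l$, they differ by at most $1$ without truncation.

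Next, $c'+\gro g{g'}{z'}=H_y(g')+O(1)\geq\theta_k(y)-O(1)$. By \eqref{ultra} at $z'$, the numbers $H_{(g,h')}(a)$ and $H_{y'}(a)$ agree up to $O(1)$ after truncation from above at $\theta_k(y)$.
\end{proof}

\paragraph{Consequences of rigidity.}

\begin{lemm}\label{rigid}
If $\Delta$ is large enough, there is an integer $R\geq1$ such that for every $\Theta$ there is a finite set $T_\Theta\subset G$ with the following property. Let $y\in Y$, $a,a'\in G$ and $u,u'\in B_\Theta$. If the intervals $[H_y(au),H_y(a)]$ and $[H_y(a'u'),H_y(a')]$ share a segment of length $R$, then $a^{-1}a'\in T_\Theta$.
\end{lemm}

\begin{proof}
For each $u\in B_\Theta$, fix a geodesic $[o,uo]$ and a finite $1$-dense subset of it. By \eqref{height} and (H1), the geodesics $a[o,uo]$ and $a'[o,u'o]$ both pass within $O(1)$ of two points at distance $R-O(1)$ from each other. So there are chosen points $p,q\in[o,uo]$ and $p',q'\in[o,u'o]$, with $d(p',q')\geq R-O(1)$, such that $a^{-1}a'$ sends $p',q'$ within $O(1)$ of $p,q$. There are finitely many such quadruples. If $g_1$ and $g_2$ serve for the same quadruple, then $g_1^{-1}g_2$ moves $p'$ and $q'$ by $O(1)$. For a large universal $\Delta$ and $R\geq R_0+O(1)$, this leaves finitely many possibilities.
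\end{proof}

Fix an integer $r$. A \emph{line} is a coset $\ell=x\langle c\rangle$ with $c\in B_r$ loxodromic. Its \emph{ends} are the two fixed points of $xcx^{-1}$ in $\partial X$. Let $\mathcal L$ be the $G$-set of unordered pairs of ends of lines. Let $I_y(\ell)$ be the smallest closed interval containing $H_y(\ell)$. We call its maximum the \emph{top} of $\ell$.

\begin{lemm}\label{lines}
There is $\omega=\omega(r)$ such that, if $I_y(\ell)$ and $I_y(\ell')$ share a segment of length $\omega$, then $\ell$ and $\ell'$ have the same ends and their tops differ by at most $\omega$. The stabilizers of $\mathcal L$ are virtually cyclic.
\end{lemm}

\begin{proof}
Lines are uniform quasi-geodesics. By their stability and (H1), there is $\Theta'$, independent of $y$ and $\ell$, with the following property. If $[s-\Theta',s+\Theta']\subset I_y(\ell)$, then there are $a,au\in\ell$ with $u\in B_{\Theta'}$, $H_y(au)\leq s-R$ and $H_y(a)\geq s$. Note that $H_y(a)\leq s+\lambda\Theta'$.

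If $I_y(\ell)\cap I_y(\ell')$ is long enough, apply this to both lines at $|T_{\Theta'}|+1$ values of $s$ that are more than $\lambda\Theta'$ apart. Lemma~\ref{rigid} gives distinct $a_1,a_2\in\ell$ and $a_1',a_2'\in\ell'$ with $a_1^{-1}a_1'=a_2^{-1}a_2'\in T_{\Theta'}$. Writing $\ell=x\langle c\rangle$ and $\ell'=x'\langle c'\rangle$, the element $a_2a_1^{-1}=a_2'a_1'^{-1}$ is a non-trivial power of both $xcx^{-1}$ and $x'c'x'^{-1}$. So the lines have the same ends. They are then at uniformly bounded Hausdorff distance, which bounds the difference of their tops.

Suppose that $f\in G$ preserves the ends of $\langle c\rangle$. Apply the above to $\langle c\rangle$ and $f\langle c\rangle$, with $y=(c^{-j},d(\cdot,c^j))$ for large $j$. We get $f\in\langle c\rangle T_{\Theta'}\langle c\rangle$ and $\langle c\rangle\cap f\langle c\rangle f^{-1}\neq1$. So the stabilizer is a finite union of double cosets of $\langle c\rangle$, each a finite union of left cosets.
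\end{proof}

\paragraph{Marked vertices.}
Order $S$. Let $\mathrm{sl}(a,b)$ be the geodesic from $a$ to $b$ in the Cayley graph of $G$ whose label is lexicographically least. A subpath of such a path is again of this form. The next statement is Krieger's marker lemma \cite[Lemma 10.1.8]{LM} for the full shift on $S$, combined with the periodicity lemma of Fine and Wilf.

\begin{lemm}\label{krieger}
For every $r$ there are $L\geq r$ and a set $\mathcal M$ of words of length $2L$ with the following properties. Call a vertex of a path \emph{marked} if the path continues for $L$ steps on each side of it and these $2L$ letters form a word of $\mathcal M$.
\begin{enumerate}
\item Two marked vertices of a path are at least $r$ steps apart.
\item Suppose that the consecutive vertices $x_p,\dots,x_q$ are unmarked and at least $L$ steps from the ends of the path. Then the word read from $x_{p+r}$ to $x_{q-r}$ has a period less than $r$.
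\end{enumerate}
\end{lemm}

\paragraph{Choice of the constants.}
Fix $n$ and put, in this order,
\begin{gather*}
\alpha=n\lambda+C,\quad R'=R+1+2C,\quad\Theta=2nR',\quad D=|T_\Theta|,\\
\kappa=1/(7n\lambda),\quad r=3200\,\alpha\lambda D^2/\kappa^2 .
\end{gather*}
We may assume $1\in T_\Theta$. Take $\omega$ and $L$ for this $r$. Let $M$ be a multiple of $7n\lambda$ that is sufficiently large in terms of everything chosen so far. Finally put
\[
\rho=3\lambda M,\quad k_0=2\rho n,\quad k_1=2k_0,\quad k_2=k_1+M,\quad t(y)=\theta_{k_2}(y).
\]

Let $U_y$ be the set of $a\in G$ such that $H_y(a)-H_y(au)\geq R+1$ for some $u\in B_\Theta$. By Lemma~\ref{rigid},
\begin{equation}\label{count}
\text{at most $D$ elements of $U_y$ have their height in a given interval of length $1$.}
\end{equation}

Call $y=(g,h)$ and $y'=(g',h')$ \emph{adjacent} if $|g^{-1}g'|\leq n$ and $|h-h'|\leq1/(2\rho)$ on $gB_{k_0+k_2}\cup g'B_{k_0+k_2}$. This makes $Y$ a graph. Lemma~\ref{compare} applies, in either order, with $(k,l)=(k_0,k_2)$ to points at most $2\rho$ steps apart. It applies with $(k,l)=(n,k_2)$ to adjacent points. In particular,
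\begin{equation}\label{theta}
|\theta_j(y)-\theta_j(y')|\leq\alpha\qquad\text{for adjacent $y,y'$ and $j\leq k_2$.}
\end{equation}

We are going to colour $Y$ with $0,\dots,4$. To each $y$ of non-zero colour we will attach a number $\beta(y)$ such that
\begin{equation}\label{goal}
\theta_{k_2}(y)\leq\beta(y)\leq\theta_{k_0}(y),\qquad\beta(y)-\beta(y')=O(1)\ \text{ for adjacent $y,y'$ of the same colour.}
\end{equation}
Each $\beta(y)$ will be an average, and we use the following observation. Suppose that $u_1,\dots,u_\nu$ and $u_1',\dots,u_\nu'$ lie in an interval of length $w$, and let $c\geq0$. If $u'_{j+p}\leq u_j+c$ for all $j\leq\nu-p$, or if $u'_j\leq u_{j+p}+c$ for all $j\leq\nu-p$, then
\begin{equation}\label{mean}
\operatorname{mean}(u')\leq\operatorname{mean}(u)+c+pw/\nu .
\end{equation}

\paragraph{Slow points.}
Give $y$ colour $1$ if $\theta_{k_0}(y)-\theta_{k_1}(y)\leq(k_1-k_0)/n$. Otherwise, give it colour $2$ if $\theta_{k_1}(y)-\theta_{k_2}(y)\leq(k_2-k_1)/n$. For colour $i\in\{1,2\}$, let $\beta(y)$ be the mean of the $\theta_j(y)$ over $k_{i-1}<j\leq k_i$.

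For adjacent points of colour $i$, inequality \eqref{mean} applies with $\nu=k_i-k_{i-1}\geq n\alpha$, $p=n$, $c=C$ and $w=2\nu/n+\alpha$. This uses Lemma~\ref{compare}(i) and \eqref{theta}. So $|\beta(y)-\beta(y')|\leq C+3$, and \eqref{goal} holds.

\paragraph{Fast points.}
Let $y$ be a remaining point and $t=t(y)$. Then
\begin{equation}\label{buffer}
\theta_{k_0}(y)>t+2\rho,\qquad\theta_{k_1}(y)>t+M/n .
\end{equation}
Choose $w\in gB_{k_2}$ of height $t$, and let $x_0,\dots,x_M=w$ be the last $M$ steps of $\mathrm{sl}(g,w)$. Their heights lie in $[t,t+\lambda M]$. Since $x_0\in gB_{k_1}$, we have $H_y(x_0)>t+M/n$.

Call $x_i$, for $i\leq M-\Theta$, \emph{steep} if $H_y(x_i)-H_y(x_{i+\Theta})\geq R'$. Steep vertices belong to $U_y$. The sum of these differences over all $i\leq M-\Theta$ telescopes, and is at least $\Theta(M/n-2\lambda\Theta)$. Each term is at most $\lambda\Theta$, and the terms that are not steep contribute at most $MR'=\Theta M/(2n)$. So there are at least $M/(2n\lambda)-2\Theta\geq3\kappa M$ steep vertices.

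Let $x_p$ and $x_q$ be the steep vertices of rank $\kappa M$ and $2\kappa M$. At least $\kappa M/2$ steep vertices have index at most $p-L$, and at least $\kappa M/2$ have index at least $q+L$. There are two cases.

\medskip\noindent\textbf{Case 1.} \emph{Some $x\in\{x_p,\dots,x_q\}$ is marked.} Then $x$ is a marked vertex of $\mathrm{sl}(a,b)$ for at least $(\kappa M/2)^2$ pairs $(a,b)$ of steep vertices. We put $b(y)=H_y(x)$.

\medskip\noindent\textbf{Case 2.} \emph{None is marked.} The word from $x_{p+r}$ to $x_{q-r}$ then has a period less than $r$. Let $c\in B_r$ be the element represented by its first period. This stretch contains at least $\kappa M-2r$ steep vertices, and each of its vertices is within $r$ steps of a vertex of the stretch of the form $x_{p+r}c^j$. By \eqref{count}, the heights of the latter span an interval of length at least $\kappa M/(2D)$.

Since $B_r$ is finite and $M$ is large, (H4) shows that $c$ is loxodromic. So $\ell(y)=x_{p+r}\langle c\rangle$ is a line. If its top is at least $t+\rho$, we give $y$ colour $0$. Otherwise we let $b(y)$ be its top.

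\medskip
Every point not yet coloured now has a \emph{reference height} $b(y)\in[t(y),t(y)+\rho]$.

\begin{lemm}\label{zero}
If $y,y'$ are adjacent and of colour $0$, then $\ell(y)$ and $\ell(y')$ have the same ends.
\end{lemm}

\begin{proof}
Write $t=t(y)$ and $t'=t(y')$. The interval $I_y(\ell(y))$ contains $[t+\lambda M,t+3\lambda M]$. By \eqref{buffer} and Lemma~\ref{compare}(ii) for the pair $(y',y)$, the interval $I_y(\ell(y'))$ contains $[t'+\lambda M+C,t'+3\lambda M-C]$. As $|t-t'|\leq\alpha$ and $M$ is large, Lemma~\ref{lines} applies.
\end{proof}

\paragraph{Reference heights are sparse.}
Let $W_j(y)$ be the set of reference heights of all points at most $j$ steps from $y$. If $y$ and $y'$ are adjacent, then $W_j(y)\subset W_{j+1}(y')$.

\begin{lemm}\label{sparse}
Some point of $[t(y),t(y)+\lambda M]$ is at distance at least $3\alpha$ from $W_{2\rho}(y)$.
\end{lemm}

\begin{proof}
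Call $x\in G$ \emph{popular} if it is a marked vertex of $\mathrm{sl}(a,b)$ for at least $(\kappa M/2)^2$ pairs $(a,b)\in U_y^2$ with $|a^{-1}b|\leq M$. Call a line $\ell$ \emph{long} if $I_y(\ell)$ has length at least $\kappa M/(3D)$.

Let $y'$ be a point with a reference height, at most $2\rho$ steps from $y$. Apply Lemma~\ref{compare}(ii) to $(y',y)$. By \eqref{buffer}, the functions $H_y$ and $H_{y'}$ differ by at most $C$ on the path chosen for $y'$. So the steep vertices of that path belong to $U_y$. In Case 1, the chosen vertex $x$ is therefore popular, and $|b(y')-H_y(x)|\leq C$. In Case 2, the line $\ell(y')$ is long. Moreover $b(y')$ lies more than $C$ inside the interval of truncation, so it is within $C$ of the top of $\ell(y')$ for $H_y$.

Let $J=[t(y)-\lambda M,t(y)+2\lambda M]$. Let $\Sigma\subset J$ consist of the heights of popular elements and the tops of long lines that lie in $J$. Since $C\leq\alpha$ and $4\alpha<\lambda M$, it suffices to show that the $4\alpha$-neighbourhood of $\Sigma$ has measure less than $\lambda M$.

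A path of length at most $M$ that meets a height in $J$ has all its heights in a fixed interval of length $5\lambda M$. By \eqref{count}, at most $(5\lambda MD)^2$ pairs $(a,b)$ are relevant. Each path carries at most $2M/r$ marked vertices. The number of popular elements with height in $J$ is thus at most
\[
\frac{(5\lambda MD)^2\cdot2M/r}{(\kappa M/2)^2}=\frac{200\lambda^2D^2M}{\kappa^2r}=\frac{\lambda M}{16\alpha}.
\]
They contribute measure at most $\lambda M/2$.

By Lemma~\ref{lines}, the tops of two long lines differ by at most $\omega$ or by at least $\kappa M/(3D)-\omega$. Those in $J$ are covered by intervals of length $2\omega$ whose number is bounded independently of $M$. For large $M$ they contribute less than $\lambda M/2$.
\end{proof}

\paragraph{The last two colours.}
Let $y$ have a reference height, and write $t=t(y)$. For an adjacent point $y'$, write $t'=t(y')$, so that $|t-t'|\leq\alpha$.

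Give $y$ colour $3$ if $W_\rho(y)$ misses $[t-\alpha,t+\alpha]$. In that case put
\[
u_j(y)=\inf\bigl(W_j(y)\cap[t,\infty)\bigr),\qquad1\leq j\leq\rho .
\]
This number lies in $[t,t+\rho]$, because $b(y)\in W_j(y)$. Suppose that $y'$ also has colour $3$. Every element of $W_j(y)\cap[t,\infty)$ exceeds $t+\alpha\geq t'$. Hence $u_{j+1}(y')\leq u_j(y)$.

Otherwise give $y$ colour $4$, and put
\[
u_j(y)=\inf\{s\geq t: d(s,W_j(y))\geq3\alpha\},\qquad\rho<j\leq2\rho .
\]
This number lies in $[t,t+\rho]$ by Lemma~\ref{sparse}. Suppose that $y'$ also has colour $4$, and let $s\geq t'$ be at distance at least $3\alpha$ from $W_{j+1}(y')$. Choose $p\in W_\rho(y)$ with $|p-t|\leq\alpha$. Then $|s-p|\geq3\alpha$ and $s\geq p-2\alpha$, so $s\geq p+3\alpha\geq t$. Hence $u_j(y)\leq u_{j+1}(y')$.

In both cases let $\beta(y)$ be the mean of the $u_j(y)$. Inequality \eqref{mean} applies with $\nu=\rho$, $p=1$, $c=0$ and $w=\rho+\alpha$, and gives $|\beta(y)-\beta(y')|\leq2$. Together with \eqref{buffer}, this proves \eqref{goal}.

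\begin{proof}[Proof of Theorem~\ref{markers}]
If $y$ has colour $0$, let $\mu(y)$ be the pair of ends of $\ell(y)$. Otherwise choose $w\in gB_{k_2}$ of height $t(y)$. By \eqref{goal} we have $0\leq h(g)-\beta(y)\leq h(g)-H_y(w)\leq d(g,w)$. Let $\mu(y)$ be the point at distance $h(g)-\beta(y)$ from $g$ on a geodesic $[g,w]$ of $X$.

Let $y,y'$ be adjacent and of the same non-zero colour. A single pair $(z,c)$ represents both $h$ and $h'$ on $\{g,g',w,w'\}$. By \eqref{height} and (H2), $\mu(y)$ is within $O(1)$ of a point of $[g,z]$ at distance $\beta(y)-c+O(1)$ from $z$. The same holds for $\mu(y')$ and $[g',z]$. Now $\beta(y')=\beta(y)+O(1)$, and
\[
\beta(y)\leq\theta_{k_0}(y)\leq H_y(g')=c+\gro g{g'}z+O(1).
\]
So (H2) gives $d(\mu(y),\mu(y'))=O(1)$.

The colouring is $G\times\R$-invariant, and $\mu$ is $G$-equivariant and $\R$-invariant. Give $h\in Z$ the colour and the marker of $(1,h)$. If $\eta$ is small and $(h',s,h)$ is an $(n,\eta)$-arrow, then $s\cdot(1,h)$ is adjacent to $(1,h')$ after adding a constant. Lemma~\ref{zero} gives (i), and the previous paragraph gives (ii).
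\end{proof}

\section{Hyperbolically embedded subgroups and rotation families}\label{rot}

\paragraph{Rotation families.}
Let $G$ act on a $\delta$-hyperbolic space $X$. A \emph{$\sigma$-rotation family} consists of an invariant set of \emph{apices}, pairwise at distance at least $\sigma$, and of subgroups $H_v\leq\Stab(v)$ with $H_{gv}=gH_vg^{-1}$. One requires $d(x,hx)=2d(x,v)$ for all $h\in H_v\setminus\{1\}$ and $x\in B(v,\sigma/10)$. We take the \emph{rotation groups} $H_v$ to be non-trivial, and write $K$ for the group they generate. A set $W$ is \emph{$2\delta$-quasi-convex} if $d(x,W)\leq\gro w{w'}x+2\delta$ for all $x\in X$ and $w,w'\in W$.

\begin{theo}[{\cite{DGO,Cou,ACG}}]\label{known}
If $\sigma$ is large enough in terms of $\delta$, the following hold.
\begin{enumerate}
\item The space $\bar X=X/K$ is $900\delta$-hyperbolic, and $K$ is a free product of rotation groups.
\item For $h\in H_v\setminus\{1\}$ and $x\in X$ we have $\gro x{hx}v\leq2\delta$. An element of $K$ lying in no rotation group moves every point by at least $\sigma/2$.
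\item If $\bar g\in G/K$ is loxodromic on $\bar X$, it has a pre-image $g$ such that $\langle g,K\rangle$ is the free product of $\langle g\rangle$ and of rotation groups.
\item Let $Q\leq G$ preserve a non-empty $2\delta$-quasi-convex set $W$ and a set $V$ of apices, with $H_v\leq Q$ for $v\in V$. Assume that every apex $v\notin V$ satisfies $Q\cap\Stab(v)=1$ and $d(v,W)>5\delta$. Then $\langle Q,K\rangle$ is the free product of $Q$ and of rotation groups.
\end{enumerate}
\end{theo}

In \cite{ACG}, item (i) is Theorem 3.2 and item (iii) is Theorem 3.17. Item (ii) consists of Lemma 3.4 and of Lemma 3.14, applied to the windmills grown from a point; compare \cite[Theorem 5.3]{DGO}. In (iv), Lemma 3.5 shows that $(W,Q,V)$ is an extended windmill, and one iterates Proposition 3.8 as in the proof of Theorem 3.3.

By (ii), if $x$ is at distance at least $\sigma/10$ from all apices, then
\begin{equation}\label{free}
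d(x,kx)\geq\sigma/10\qquad\text{for all }k\in K\setminus\{1\}.
\end{equation}

\paragraph{The coned-off space.}
Recall that $\{P_1,\dots,P_m\}$ is \emph{hyperbolically embedded} in $G$ if there is $\mathcal S\subset G$ with the following two properties \cite{DGO}. First, the Cayley graph for the alphabet $\mathcal S\sqcup P_1\sqcup\dots\sqcup P_m$ is connected and hyperbolic. Second, for all $i$ and $k$, only finitely many elements of $P_i$ are joined to $1$ by a path of length at most $k$ that uses no $P_i$-edge between vertices of $P_i$.

\begin{prop}[{\cite{DGO,Osi16}}]\label{space}
There is $\delta>0$ such that, for every integer $\sigma\geq1$, the group $G$ acts acylindrically on a $\delta$-hyperbolic graph $X$ with the following properties.
\begin{enumerate}
\item There are \emph{cone points}, indexed equivariantly by the cosets $gP_i$ and pairwise at distance at least $\sigma$. The stabilizers of two distinct cone points have finite intersection.
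\item For each cone point $v$, the punctured ball $B(v,\sigma)\setminus\{v\}$ is locally finite, and $\Stab(v)$ acts on its vertices freely with finitely many orbits.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 5.4]{Osi16}, we may choose $\mathcal S$ so that the action on the above Cayley graph is acylindrical. Let $X$ be the graph built in the proof of \cite[Theorem 6.35]{DGO}. It is obtained by attaching to each coset $gP_i$ a combinatorial horoball of depth $\sigma$ and coning off the last level. It is shown there that $X$ is $\delta$-hyperbolic with $\delta$ independent of the depth. The horoballs are based on locally finite, possibly disconnected, Cayley graphs of the $P_i$, since the relative presentation can be taken strongly bounded \cite[Theorem 4.24]{DGO}. This gives (ii). The graph $X$ is equivariantly quasi-isometric to the Cayley graph, so the action is acylindrical. Finite intersections come from \cite[Proposition 4.33]{DGO}.
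\end{proof}

Fix $\sigma$ so large that Theorem~\ref{known} applies and that every term $O(\delta)$ below is less than $\sigma/100$. Put $\bar\delta=900\delta$, and note that $\Delta\bar\delta=O(\delta)$.

Let $v$ be the cone point of $P_i$, and let $x\in B(v,\sigma/10)$. If $h\in P_i$ satisfies $d(x,hx)<2d(x,v)$, then a geodesic $[x,hx]$ stays in the punctured ball. By Proposition~\ref{space}(ii), such elements $h$ fall into finitely many $P_i$-conjugacy classes. Let $\Phi$ contain a representative of each non-trivial such class, for every $i$.

Now let $N_i\trianglelefteq P_i$ be disjoint from $\Phi$. We may assume that some $N_i$ is non-trivial. The conjugates of the non-trivial $N_i$ then form a $\sigma$-rotation family, whose apices are the corresponding cone points.

\begin{proof}[Proof of Theorem~\ref{main}(i) and (ii)]
By Theorem~\ref{known}(ii), an element of $K$ that fixes a cone point is a rotation about that point. So $K\cap P_i=N_i$, and (i) follows from Theorem~\ref{known}(i).

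Let $\bar g$ have infinite order. If it is loxodromic on $\bar X$, use Theorem~\ref{known}(iii).

Suppose next that some pre-image $g$ fixes an apex $v$. Put $Q=\langle g\rangle H_v$. For an apex $v'\neq v$, the group $Q\cap\Stab(v')$ is finite. It lies in $H_v$ because $Q/H_v\cong\Z$, so it is trivial by Theorem~\ref{known}(ii). Apply Theorem~\ref{known}(iv) with $W=V=\{v\}$.

In the remaining case, (H4) provides a pre-image $g$ and a point $x$ with $d(x,gx)=O(\delta)$. A suitable $O(\delta)$-neighbourhood $W$ of the union of all geodesics between points of $\langle g\rangle x$ is $2\delta$-quasi-convex \cite[Section 2]{ACG}. By (H3), $g$ moves each point of $W$ by $O(\delta)$. It moves each apex by at least $\sigma$, so all apices are more than $5\delta$ from $W$. A non-trivial power of $g$ fixing an apex $v$ would also fix $gv\neq v$, contradicting Proposition~\ref{space}(i). Apply Theorem~\ref{known}(iv) with $Q=\langle g\rangle$ and $V=\emptyset$.
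\end{proof}

The quotient $\bar X$ is again a graph, hence a geodesic space. The next lemma is a variant of the preservation of acylindricity in \cite[Section 5]{DGO}.

\begin{lemm}\label{quotient}
The action of $\bar G$ on $\bar X$ is $\Delta\bar\delta$-rigid.
\end{lemm}

\begin{proof}
Let $\bar\gamma$ be a geodesic of length greater than $\sigma$, and let $\bar g$ move its endpoints by at most $\Delta\bar\delta$. By (H3), $\bar g$ moves every point of $\bar\gamma$ by at most some constant $e=O(\delta)$.

Suppose that a point of $\bar\gamma$ is at distance exactly $\sigma/10$ from the image of an apex. Lift it to a point $p$ at distance $\sigma/10$ from an apex $v$. Some pre-image $g$ of $\bar g$ moves $p$ by at most $e$. Then $g$ fixes $v$, and $[p,gp]$ lies in the punctured ball. Proposition~\ref{space}(ii) leaves finitely many possibilities for $g$.

Otherwise $\bar\gamma$ lifts to a geodesic $\gamma$ that stays at distance more than $\sigma/10$ from all apices. For each $p\in\gamma$, some pre-image $g_p$ of $\bar g$ moves $p$ by at most $e$. By \eqref{free}, $g_p$ is locally constant along $\gamma$, hence constant. If $\gamma$ is long enough, acylindricity of the action on $X$ leaves finitely many possibilities.
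\end{proof}

\section{Liftable actions}\label{seclift}

\paragraph{Closure properties.}
The following facts can be found in \cite{Luck}; see also \cite[Proposition 5.1]{ACG}.

\begin{prop}\label{closure}
The class $\FJ$ contains all virtually cyclic groups. It is closed under subgroups, finite index overgroups, finite direct products, free products and directed colimits. If $G\to\bar G$ is onto, $\bar G\in\FJ$, and the pre-image of every torsion-free cyclic subgroup is in $\FJ$, then $G\in\FJ$.
\end{prop}

\paragraph{Lifts.}
Let a finitely generated group $G$ act on a compact metric space $Z$.

\begin{defi}
A \emph{lift} over $A\subset Z$ at scale $(n,\eta)$ consists of a group $\Gamma\in\FJ$, a homomorphism $\Gamma\to G$, and a pre-image $c(z',s,z)\in\Gamma$ of $s$ for each $(n,\eta)$-arrow lying in $A$. We require
\[
c(z'',s's,z)=c(z'',s',z')\,c(z',s,z)
\]
whenever all three terms are defined. The action is \emph{finitely liftable} if there is $N$ such that, for every $n$ and some $\eta>0$, the space $Z$ is the union of $N+1$ subsets admitting lifts at scale $(n,\eta)$.
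\end{defi}

By taking free products, we may assume that all these lifts use the same group $\Gamma$ and that $\Gamma\to G$ is onto. Finite liftability does not depend on the generating set or on the metric. It passes to finitely generated subgroups.

\begin{lemm}\label{lifts}\leavevmode
\begin{enumerate}
\item Let $\mu$ map $A$ to a $G$-set with stabilizers in $\FJ$. If $s\mu(z)=\mu(z')$ for all $(n,\eta)$-arrows lying in $A$, then $A$ has a lift at scale $(n,\eta)$.
\item If $A$ has a lift at scale $(3n,\eta')$ and $\eta$ is small enough, then the set of points joined to $A$ by an $(n,\eta)$-arrow has a lift at scale $(n,\eta)$.
\item If the action of $G$ on $Z$ is finitely liftable and $F$ is a finite group, then so is the action of $G\wr F$ on $Z^F$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Choose a base point in each orbit, and elements $g_z$ carrying the appropriate base point to $\mu(z)$. Let $\Gamma$ be the free product of the stabilizers of the base points and of the free group on symbols $[g]$, $g\in G$. Put $c(z',s,z)=[g_{z'}]\,(g_{z'}^{-1}sg_z)\,[g_z]^{-1}$.

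(ii) For each such point $z$, choose an arrow $(\hat z,s_z,z)$ with $\hat z\in A$, and a pre-image $\gamma_z\in\Gamma$ of $s_z$. Send $(z',s,z)$ to $\gamma_{z'}^{-1}c(\hat z',s_{z'}ss_z^{-1},\hat z)\gamma_z$.

(iii) Put $N'=(N+1)|F|$ and fix $n$. By (ii) at a larger scale, there are $\eta>0$ and a cover $Z=A_0\cup\dots\cup A_N$ with the following property. Let $\phi_i(z)$ be the distance from $z$ to $A_i$ in the graph whose edges are the $(n,\eta)$-arrows. Then $\{\phi_i\leq N'\}$ has a lift $c_i$ at scale $(n,\eta)$, with values in a common group $\Gamma$.

Give $(z_f)\in Z^F$ a colour $k\in\{0,\dots,N'\}$ such that none of the $N'$ numbers $\phi_i(z_f)$ equals $k+1$. Let $i_f$ be the least $i$ with $\phi_i(z_f)\leq k$. An $(n,\eta)$-arrow of $Z^F$ consists of an element $\pi\in F$ and of $(n,\eta)$-arrows from $z_f$ to $z'_{\pi f}$. If its endpoints have the same colour, then $i'_{\pi f}=i_f$, because each $\phi_i$ changes by at most $1$. Lift the $f$-th arrow by $c_{i_f}$. Together with $\pi$, this defines a lift with values in $\Gamma\wr F\in\FJ$.
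\end{proof}

\begin{theo}\label{criterion}
A finitely generated group with a finitely liftable action on a good space belongs to $\FJ$.
\end{theo}

The proof follows the plan of \cite{BLR,BL}: we transfer to $Z$ and then apply excision. Two features differ. The groups $\Gamma$ need not embed in $G$, and $Z$ may be infinite-dimensional. For $K$-theory, a dimension bound on the transfer space was already avoided in \cite{BKW}.

Finite products of good spaces are good. By Lemma~\ref{lifts}(iii), it therefore suffices to treat the two assembly maps of $G$ itself. We replace the metric of $Z$ by $\sup_g2^{-|g|}d(gz,gz')$, so that each $g$ is $2^{|g|}$-Lipschitz.

\paragraph{The obstruction category.}
Fix the coefficients $\mathcal A$. Let $\cB$ be the additive $G$-category of locally finite $\mathcal A$-modules over $E\times[1,\infty)$ that have compact support in $E$, with equivariantly continuously controlled morphisms. For an epimorphism $\Gamma\to G$, the category $\cB\rtimes\Gamma$ has the same objects as $\cB$. Its morphisms $b\to b'$ are the finite sums $\sum f_\gamma\gamma$, with $f_\gamma\colon\gamma b\to b'$ in $\cB$. This is the obstruction category $\mathcal O^\Gamma(E)$ of \cite[Section 3]{BLR} and \cite[Sections 4 and 5]{BL}. We use two facts from these references.

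First, the groups $K_*(\cB\rtimes\Gamma)$ and $\Linf_*(\cB\rtimes\Gamma)$ are the relative terms of the assembly maps of $\Gamma$, for the family of subgroups with virtually cyclic image in $G$. By the transitivity principle, they vanish when $\Gamma\in\FJ$. Second, the conjecture holds for $G$ if $K_*(\cB\rtimes G)=0$ and $\Linf_0(\cB\rtimes G)=0$ for all $\mathcal A$.

Throughout, $K$-theory is non-connective. When all $K$-groups of an additive category vanish, all decorations of its $L$-theory agree, by the Rothenberg sequences.

\paragraph{Controlled categories.}
Let $(G',Z')$ be either $(G,Z)$ or $(G\times C_2,Z\times Z)$, where the generator $\tau$ of $C_2$ exchanges the factors. Both actions are finitely liftable, since $G\times C_2\leq G\wr C_2$. The group $G'$ acts on $\cB$ through $G$.

For each $n$, choose $\eta_n>0$ and a cover $Z'=A_{0,n}\cup\dots\cup A_{N,n}$, with lifts $c_{i,n}$ at scale $(n,\eta_n)$ to a group $\Gamma_n$ that surjects onto $G'$. By Lemma~\ref{lifts}(ii), we may assume that $c_{i,n}$ is defined over all points joined to $A_{i,n}$ by an $(n,\eta_n)$-arrow. Put $\epsilon_n=\eta_n/n$. A \emph{$k$-arrow} at level $n$ is a $(k,k\epsilon_n)$-arrow. Products of two $k$-arrows, and inverses of $k$-arrows, are $k'$-arrows for some $k'$ independent of $n$.

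From now on, sequences indexed by $n$ are considered as germs at infinity. A \emph{cell} is an object of $\cB$ together with a \emph{location} in $Z'$. Let $\cC$ be the following additive category. Its objects are sequences of finite families of cells. Its morphisms are the sequences of matrices over $\cB\rtimes G'$ that are \emph{controlled}. This means that there is $k$ such that every non-zero component $fs$, from a cell at $z$ to a cell at $z'$, defines a $k$-arrow $(z',s,z)$. An involution on $\mathcal A$ induces one on $\cC$.

Let $\cD$ be the following differential graded category. Its objects are sequences of finite chain complexes built from cells. We impose no bound on their length. We do require a single $k$ such that every chain of consecutive non-zero components of the differential, of any length, composes to a $k$-arrow. Morphisms are controlled sequences of graded maps. The category $\cD$ is closed under shifts and cones, since a chain in a cone uses the given map at most once.

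Forgetting locations and projecting $G'$ to $G$ defines functors
\[
q\colon\cC\to\cQ,\qquad q\colon\cD\to\cQ^{\rm ch}.
\]
Here $\cQ$ is the category of germs of sequences in $\cB\rtimes G$, and $\cQ^{\rm ch}$ is that of germs of sequences of bounded complexes over $\cB\rtimes G$. Now $K$-theory commutes with filtered colimits and with products, both for additive categories \cite{Car} and for stable ones \cite{KW}. So the $K$-groups of either target are $\prod_nK_*(\cB\rtimes G)/\bigoplus_nK_*(\cB\rtimes G)$. Undecorated $L$-groups, being groups of forms and formations, also commute with products and filtered colimits.

\begin{lemm}\label{null}
The maps $K_*(\cD)\to K_*(\cQ^{\rm ch})$ and $\Linf_*(\cC)\to\Linf_*(\cQ)$ induced by $q$ are zero.
\end{lemm}

\begin{proof}
A \emph{region} is a class of sequences of subsets of $Z'$ that is closed under subsets, under finite unions, and under adding all points joined to the subsets by $k$-arrows, for any fixed $k$. Regions form a distributive lattice, with operations $\cap$ and $+$. Let $\cD_\fA$ and $\cC_\fA$ be the full subcategories of objects whose locations form a sequence in $\fA$.

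Take a sequence $A\in\fA$ and an object of $\cD$. Its cells located in $A$, together with all cells reached from them by chains of the differential, span a subcomplex in $\cD_\fA$. This has two consequences. Every object of $\cD_{\fA+\fB}$ is an extension of an object of $\cD_\fB$ by one of $\cD_\fA$. Every chain map from an object of $\cD_\fA$ to one of $\cD_\fB$ factors through a subcomplex in $\cD_{\fA\cap\fB}$. By the usual criterion for Verdier quotients,
\[
\cD_\fA/\cD_{\fA\cap\fB}\longrightarrow\cD_{\fA+\fB}/\cD_\fB
\]
is an equivalence. By localization \cite{Sch}, the functor $\fA\mapsto\mathbf K(\cD_\fA)$ takes the square formed by $\fA\cap\fB$, $\fA$, $\fB$ and $\fA+\fB$ to a homotopy pushout. The same holds for $\fA\mapsto\mathbf L^{\langle-\infty\rangle}(\cC_\fA)$, because the inclusions are Karoubi filtrations with equivalent quotients \cite{CP}.

Let $\fA_i$ be the region generated by $(A_{i,n})_n$. For $\emptyset\neq I\subset\{0,\dots,N\}$, let $\cD_I$ and $\cC_I$ be the categories attached to $\bigcap_{i\in I}\fA_i$. The sum of the $\fA_i$ contains all sequences. By induction on $N$,
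\[
\mathbf K(\cD)\simeq\operatorname{hocolim}_{I\neq\emptyset}\mathbf K(\cD_I),\qquad
\mathbf L^{\langle-\infty\rangle}(\cC)\simeq\operatorname{hocolim}_{I\neq\emptyset}\mathbf L^{\langle-\infty\rangle}(\cC_I).
\]

Let $\Gamma_{n,I}\leq\Gamma_n^I$ be the fibre product of $|I|$ copies of $\Gamma_n$ over $G'$. It belongs to $\FJ$ and surjects onto $G$. Define $\cQ_I$ and $\cQ_I^{\rm ch}$ as before, using $\cB\rtimes\Gamma_{n,I}$ at level $n$. Their $K$-groups vanish, since $K$-theory commutes with products. The decorations on $\cQ_I$ then agree, so its $L$-groups vanish as well.

Replace the letter $s$ in each component of a morphism by $(c_{i,n}(z',s,z))_{i\in I}$, and forget the locations. For a given morphism of $\cD_I$ or $\cC_I$, this is defined for all large $n$. By the cocycle identity, it gives functors $\cD_I\to\cQ_I^{\rm ch}$ and $\cC_I\to\cQ_I$, the latter compatible with involutions. These functors commute with $q$ and with the inclusions and projections associated to subsets of $I$. So both maps in the statement factor through a homotopy colimit of contractible spectra.
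\end{proof}

\paragraph{The transfer in $K$-theory.}
Take $(G',Z')=(G,Z)$. We embed $\cD$ as a full subcategory of a larger differential graded category $\cD^+$. In $\cD^+$ there may be infinitely many cells, each located at a compact subset of $Z$. Matrices are column-finite, and differentials need only be controlled. A component $fs$ from a cell $e$ to a cell $e'$ is allowed if $|s|\leq k$ and the location of $e'$ lies in the $k\epsilon_n$-neighbourhood of $s$ times the location of $e$.

Locate each singular simplex of $Z$ at its image. We get a functor
\[
\mathrm{tr}\colon\cB\rtimes G\to\cD^+,\qquad b\mapsto b\otimes C_*(Z),\qquad fs\mapsto fs\otimes s_* .
\]
We claim that each $\mathrm{tr}(b)$ is homotopy equivalent in $\cD^+$ to an object of $\cD$.

Choose a finite cover of $Z$ by basic open sets of diameter at most $\epsilon_n$. Let $\mathcal P$ be the poset of their non-empty intersections, and let $\mathsf P_n$ be the chain complex of its order complex. Locate a simplex $U_0\subset\dots\subset U_j$ at a point of $U_j$. Then $b\otimes\mathsf P$ is an object of $\cD$.

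Subdivision gives an equivalence between $C_*(Z)$ and the complex of singular simplices subordinate to the cover. Its maps and homotopies do not enlarge supports. For $U\in\mathcal P$, both $C_*(U)$ and the subcomplex of $\mathsf P_n$ spanned by the members contained in $U$ have the homology of a point. The acyclic carrier theorem gives an equivalence between the subordinate complex and $\mathsf P_n$ whose maps and homotopies respect these subcomplexes. We obtain controlled homotopy inverse maps
\[
p\colon C_*(Z)\to\mathsf P,\qquad\iota\colon\mathsf P\to C_*(Z),
\]
which proves the claim.

Hence $\mathrm{tr}$ induces a map $K_*(\cB\rtimes G)\to K_*(\cD)$. Since $Z$ is contractible, the augmentation is a natural homotopy equivalence from $q\circ\mathrm{tr}$ to the diagonal functor. By Lemma~\ref{null}, the diagonal map from $K_*(\cB\rtimes G)$ to $\prod K_*(\cB\rtimes G)/\bigoplus K_*(\cB\rtimes G)$ is zero. That map is injective, so $K_*(\cB\rtimes G)=0$.

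\paragraph{The transfer in $L$-theory.}
Take $(G',Z')=(G\times C_2,Z\times Z)$, and construct $\mathsf P$, $p$ and $\iota$ for the corresponding sequence $\epsilon_n$. The $K$-groups of $\cB\rtimes G$ and of $\cQ$ now vanish, so decorations play no role for these categories. Let $(V,\psi)$ be a non-singular quadratic form over $\cB\rtimes G$. Thus $\psi=\sum\psi_ss\colon V\to V^*$, and $\psi+\psi^*$ is invertible. We must show that its class in $L_0$ is zero.

We use the multiplicative hyperbolic form of \cite{BL}. Let $\mathsf D=\mathsf P\otimes\mathsf P^*$, with cells located in $Z\times Z$ in the obvious way. For $s\in G$, put
\[
s_{\mathsf P}=ps_*\iota,\qquad s_{\mathsf D}=s_{\mathsf P}\otimes((s^{-1})_{\mathsf P})^* .
\]
The maps $s_{\mathsf D}$ form an action of $G$ up to controlled homotopy. The flip $\phi\colon\mathsf D\to\mathsf D^*$ is a symmetric chain isomorphism. It moves locations exactly by $\tau$, and $(\phi s_{\mathsf D})^*=\phi\,(s^{-1})_{\mathsf D}$. Therefore
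\[
\hat\psi=\sum_s\psi_s\,(s,\tau)\otimes\phi s_{\mathsf D}\colon\ V\otimes\mathsf D\to(V\otimes\mathsf D)^*
\]
is a controlled chain map, and $\hat\psi+\hat\psi^*$ is given by the same formula with $\psi+\psi^*$ in place of $\psi$. The latter is a controlled homotopy equivalence, with inverse obtained by transferring $(\psi+\psi^*)^{-1}$.

View $\mathsf F=V\otimes\mathsf D$ as a possibly unbounded complex over $\cC$. The cone of $\hat\psi+\hat\psi^*$ is contractible. So the cokernel of its differential with values in $\mathsf F_0\oplus(\mathsf F_{-1})^*$ is a direct summand. With the usual signs, the matrix $\left(\begin{smallmatrix}\hat\psi&0\\ d&0\end{smallmatrix}\right)$ induces a non-singular quadratic form on that summand. This is Ranicki's instant surgery obstruction \cite[Proposition 4.3]{Ran}. It involves only finitely many degrees, so boundedness is not needed to define it. It commutes with additive functors, and for a bounded complex it represents the class of the complex. We obtain a form over the idempotent completion of $\cC$, hence a class $\xi\in\Linf_0(\cC)$.

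At level $n$, after applying $q$, the complex $\mathsf D_n$ is bounded and homotopy equivalent to $\Z$. Under this equivalence each $s_{\mathsf D}$ becomes the identity and $\phi$ becomes the unit form. So the $n$-th term of $(\mathsf F,\hat\psi)$ is homotopy equivalent to $(V,\psi)$. Hence $q_*\xi$ is the diagonal image of the class of $(V,\psi)$ in $\prod L_0(\cB\rtimes G)/\bigoplus L_0(\cB\rtimes G)$. By Lemma~\ref{null}, that class is zero. This completes the proof of Theorem~\ref{criterion}.\qed

\section{Farrell-Jones and Dehn fillings}\label{secFJ}

\paragraph{Dehn fillings.}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Assume first that $\bar G$ and the $P_i$ belong to $\FJ$. Then so do the subgroups $\bar P_i$ of $\bar G$. We argue as in \cite{ACG}. By (i) and (ii), the pre-image of a torsion-free cyclic subgroup of $\bar G$ is a free product of cyclic groups and of subgroups of conjugates of the $P_i$. Proposition~\ref{closure} gives $G\in\FJ$.

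Assume now that $G$ and the $\bar P_i$ belong to $\FJ$. Then so do the $P_i$. It suffices to show that every finitely generated subgroup $\bar H\leq\bar G$ belongs to $\FJ$. By Lemma~\ref{quotient}, Theorem~\ref{markers} applies to the action of $\bar H$ on $\bar X$. We check that the resulting action on $Z$ is finitely liftable, with nine sets.

Fix $n$. The set $A_0$ has a lift by Lemma~\ref{lifts}(i). For $i\geq1$, split $A_i$ into two parts. Let $A_i'$ consist of the points whose marker is within $\sigma/10$ of the image of an apex, and let $A_i''$ be the rest.

For $z\in A_i'$, let $\bar v(z)$ be that image. Distinct images of apices are at least $\sigma$ apart, so $s\bar v(z)=\bar v(z')$ for every $(n,\eta)$-arrow lying in $A_i'$. Their stabilizers in $\bar G$ are conjugates of the $\bar P_j$. So Lemma~\ref{lifts}(i) provides a lift.

For $z\in A_i''$, choose a pre-image $\tilde\mu(z)\in X$ of $\mu(z)$. Let $\Gamma\leq G$ be the pre-image of $\bar H$; it belongs to $\FJ$. For an $(n,\eta)$-arrow $(z',s,z)$ lying in $A_i''$, choose a pre-image $c(z',s,z)\in\Gamma$ of $s$ with
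\[
d\bigl(c(z',s,z)\tilde\mu(z),\ \tilde\mu(z')\bigr)\leq\Delta\bar\delta .
\]
Whenever it is defined, the element $c(z'',s's,z)^{-1}c(z'',s',z')c(z',s,z)$ lies in $K$ and moves $\tilde\mu(z)$ by at most $3\Delta\bar\delta<\sigma/10$. It is trivial by \eqref{free}. So $c$ is a lift, and Theorem~\ref{criterion} gives $\bar H\in\FJ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{powers}]
Let $P$ be the virtually cyclic subgroup containing $g$. For a suitable $k$, every $\langle g^{jk}\rangle$ is normal in $P$ and disjoint from $\Phi$. The group $P$ and its quotients belong to $\FJ$, so Theorem~\ref{main}(iii) applies.
\end{proof}

\paragraph{Actions on complexes.}

\begin{proof}[Proof of Theorem~\ref{cat}]
We may assume that $G$ is finitely generated. Stabilizers of simplices belong to $\FJ$ by Proposition~\ref{closure}. Put $\nu=\dim X+1$.

We first attach a simplex to each point $x\in X$. List the barycentric coordinates of $x$ in decreasing order, followed by zeros. Let $k\leq\nu$ be the least index such that the $k$-th coordinate exceeds the next one by at least $\nu^{-2}$. Attach to $x$ the simplex spanned by the $k$ vertices with largest coordinates. As there are finitely many shapes, the coordinates are uniformly continuous. So there is $\epsilon>0$ such that points with the same $k$ and at distance at most $\epsilon$ get the same simplex.

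Choose an integer $J$ such that $e=(\Delta\delta)^2/J$ satisfies $4\sqrt e\leq\epsilon$. Fix $n$, and apply Theorem~\ref{markers} with $Jn$ in place of $n$. Take $\eta$ so small that its conclusions apply to every product of at most $J$ arrows of type $(n,\eta)$ or their inverses.

Let $z\in A_i$ with $i\geq1$, and let $j\leq J$. Let $F_j(z)$ be the set of points $s\mu(z_0)$, where $z_0\in A_i$ and $(z,s,z_0)$ is such a product with at most $j$ factors. These sets increase with $j$ and lie in $B(\mu(z),\Delta\delta)$. Let $c_j(z)$ and $r_j(z)$ be the circumcentre and circumradius of $F_j(z)$. Choose $j=j(z)<J$ with $r_{j+1}(z)^2-r_j(z)^2\leq e$.

In a complete CAT(0) space, nested bounded sets with circumcentres $c,c'$ and circumradii $r\leq r'$ satisfy $d(c,c')^2\leq2(r'^2-r^2)$. This is the CAT(0) inequality at the midpoint of $[c,c']$. Let $(z',s,z)$ be an $(n,\eta)$-arrow lying in $A_i$, with $j(z)=j(z')=j$. Then $sF_j(z)\subset F_{j+1}(z')$ and $F_j(z')\subset sF_{j+1}(z)$. So $r_{j+1}(z')^2-r_j(z)^2\leq2e$, and
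\[
d(sc_j(z),c_j(z'))\leq d(sc_j(z),c_{j+1}(z'))+d(c_{j+1}(z'),c_j(z'))\leq2\sqrt e+\sqrt{2e}\leq\epsilon .
\]

Partition $A_i$ according to $j(z)$ and to the index $k$ of the point $c_{j(z)}(z)$. On each part, the simplex attached to this point satisfies the hypothesis of Lemma~\ref{lifts}(i). Together with $A_0$, we have $4J\nu+1$ sets with lifts, a number independent of $n$. Theorem~\ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{artin}]
Martin and Przytycki show that such a group acts acylindrically on its coned-off Deligne complex \cite[Theorem A]{MP}. This complex is piecewise hyperbolic and CAT($-1$), with finitely many shapes. Its vertex stabilizers are trivial, infinite cyclic, or virtually the product of $\Z$ and a free group \cite[Sections 2--4]{MP}. They belong to $\FJ$, so Theorem~\ref{cat} applies.
\end{proof}

\end{document}
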